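\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\newtheorem*{thmIV}{Theorem IV}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\fu}{\mathfrak u}
\newcommand{\hY}{\hat Y}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title{Admissibility and a Chow theorem for mixed period spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed horizontal analytic subvariety of a pure or mixed period space is quasi-projective, and carries an admissible variation, as soon as it is definable in an o-minimal expansion of $\R_{\rm an,exp}$. No algebraic structure or compactification is assumed. This characterizes the closures of images of admissible period maps. In particular, a variation of mixed Hodge structure on an algebraic variety is admissible if and only if its period map is definable.
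\end{abstract}

\maketitle

\section{Introduction}

Period maps take values in complex manifolds which are, as a rule, not algebraic \cite{GRT}. Griffiths' program rests on the expectation that the horizontal subvarieties of these manifolds behave better. For the period map $\varphi:S\to\Gamma\bs\M$ of a graded-polarized variation of integral mixed Hodge structure, this has been confirmed under two hypotheses:
\begin{enumerate}
\item $S$ is an algebraic variety;
\item the variation is \emph{admissible} \cite{SZ}, \cite{Ka}: along every punctured disk at infinity, the limiting Hodge filtration and the relative weight filtration exist.
\end{enumerate}
The map $\varphi$ is then definable in $\R_{\rm an,exp}$ \cite{BKT}, \cite{BBKT}, which recovers the algebraicity of Hodge loci and of zero loci of normal functions \cite{CDK}, \cite{BP}. The closure of $\varphi(S)$ is quasi-projective \cite{BBT1}, \cite{BBT2}, and in the pure case it has a Baily--Borel compactification \cite{BFMT}.

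Both hypotheses refer to a compactification of the source. The second is automatic for pure variations \cite{Sch}, but not for mixed ones. Kaplan and Pearlstein \cite{KP} sought a condition on the extension data which would be equivalent to it. They proposed the continuous extension of Deligne's grading, and proved the equivalence for unipotent variations and under a reality assumption on the limit. In place of the first hypothesis one would like a theorem of Chow type, which recognizes the algebraic subvarieties of $\Gamma\bs\M$ among the horizontal analytic ones.

In this article we show that one condition, definability, accounts for both hypotheses.

To state the results, fix an arbitrary o-minimal expansion of $\R_{\rm an,exp}$. The word \emph{definable} refers to it throughout. Arithmetic groups are assumed neat, which can always be arranged by passing to a finite cover. The space $\Gamma\bs\M$ carries the semi-algebraic structure of \cite{BBKT}, recalled in \S2. Our first result is the converse of the main theorem of that paper.

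\begin{thmI}
A graded-polarized variation of integral mixed Hodge structure on an algebraic variety is admissible if and only if its period map is definable.
\end{thmI}

The second removes hypothesis (1) for a pure period domain $D$.

\begin{thmII}
Every closed, horizontal, definable analytic subvariety of $\Gamma\bs D$ is quasi-projective.
\end{thmII}

The main theorem removes both hypotheses at once.

\begin{thmIII}
For a closed horizontal analytic subvariety $Z\subset\Gamma\bs\M$, the following are equivalent:
\begin{enumerate}
\item[(a)] $Z$ is definable;
\item[(b)] $Z$ has a structure of quasi-projective variety on which the tautological variation is admissible;
\item[(c)] $Z$ is the closure of the image of an admissible period map from an algebraic variety.
\end{enumerate}
\end{thmIII}

The new implication is that (a) gives (b) and (c). For a Shimura variety it is the definable Chow theorem of Peterzil and Starchenko \cite{PS}. In general there is no ambient algebraic variety to which that theorem could be applied, and the algebraization theorems of \cite{BBT1}, \cite{BBT2} require an algebraic source. None of the assumptions on $Z$ can be omitted. Horizontality is needed because of $\Gamma\bs D$ itself, and closedness because of small disks. The graph of the exponential in the mixed period space $\C^*\times\C^*$ is closed and horizontal, but does not satisfy (b).

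As an application, admissible variations over non-algebraic bases give nothing new.

\begin{thmIV}
Let $X$ be a Zariski open subset of a connected compact complex manifold $\bar X$, not necessarily K\"ahler. Every graded-polarized integral variation on $X$ which is admissible with respect to $\bar X$ is the pull-back of an admissible variation on a quasi-projective variety, by a holomorphic map which is meromorphic on $\bar X$. In particular, the rank of its period map is at most the algebraic dimension of $\bar X$.
\end{thmIV}

Here is an outline of the proofs. Theorem I is proved in \S3 by induction on the length of the weight filtration. Definability keeps the canonical real grading of $W$ bounded, whereas a pole of the Hodge filtration, or an obstruction to the relative weight filtration, would make it grow. The rescaling used there is adapted from \cite[\S4]{KP}.

Theorem II is proved in \S4. Horizontality forces a subvariety to move in a collapsing direction of a Siegel set whenever it moves towards infinity. For a definable subvariety this gives finite volume to the graph of the Gauss map. We then construct a function field from $L^2$ sections and Siegel's counting argument, in the manner of Sommese \cite{So} and Mok--Zhong \cite{MZ}. The flat connection is rational over this field, and analytic continuation carries the variation to a Zariski open subset of a model.

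In \S5 we write $\Gamma\bs\M$ as a tower of torsors under intermediate Jacobians. We go down the tower to reach Theorem II, and back up with the help of Theorem I. A computation based on a theorem of Deligne is left to the appendix.

\section{Preliminaries}

In this section we fix notation, recall the definable structure of $\Gamma\bs\M$, and list the results to be quoted.

Fix a lattice $V_\Z$, a rational filtration $W$, graded polarizations and Hodge numbers. The classifying space $\M$ is open in an algebraic variety $\check\M$, and $F\mapsto\Gr F$ maps it to a product $D$ of pure period domains. Let $G$ be the group of automorphisms of $(V,W)$ which preserve the polarizations. Its unipotent radical $U$ has Lie algebra $\fu=W_{-1}\End V$. The tangent space of $\M$ at $F$ is $\mathfrak g_\C/F^0$, and the horizontal vectors are those of $F^{-1}/F^0$. An analytic set is \emph{horizontal} if its regular part is. By resolution of singularities, every holomorphic map from a manifold into such a set is then horizontal.

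Gradings of $W$ are regarded as semisimple endomorphisms. The real ones form an affine space over $\fu_\R$. The $sl_2$-splitting \cite{CKS}, \cite{KNU}, \cite{BP} attaches to every real mixed Hodge structure $(F,W)$ a real grading $\hY(F)$ of $W$. It is compatible with morphisms and tensor operations, and is smooth and semi-algebraic in $F$. The following is proved in the appendix.

\begin{lemma}\label{L}
There are constants $c_{p,q}>0$, defined for $p<0$ and $p+q<0$, with the following property. For a real Hodge structure $H$ of weight $-k<0$ put
\[
L:H_\C/F^0\to H_\R,\qquad
L(\alpha)=\sum_{p<0}c_{p,q}\big(\alpha^{p,q}+\overline{\alpha^{p,q}}\big).
\]
Then $L$ is the identity on $H_\R$, and for $\alpha\in W_{-k}\End V_\C$,
\[
\hY(e^\alpha F)\equiv\hY(F)+kL(\alpha)\mod W_{-k-1}\End V,
\]
where $L$ is computed in $H=\Gr^W_{-k}\End V$.
\end{lemma}

By its formula, $L$ preserves real Hodge substructures, and
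\begin{equation}\label{kerL}
L(\alpha)=L(i\alpha)=0\ \Rightarrow\ \alpha\in F^0,
\qquad
L(\alpha)=0\ \Rightarrow\ \alpha\in F^{1-k}.
\end{equation}
For the second implication, note that when $q\ge0$ the $(q,p)$-component of $L(\alpha)$ is $c_{p,q}\overline{\alpha^{p,q}}$.

The definable structure of $\Gamma\bs\M$ is given by a fundamental set
\[
\{F\in\M:\ \Gr F\in\mathfrak S,\ \hY(F)\in\mathfrak B\},
\]
where $\mathfrak S$ is a finite union of Siegel sets and $\mathfrak B$ is bounded \cite[\S3]{BBKT}. A definable set has finitely many connected components. Hence \emph{any continuous lift to $\M$ of a definable map into $\Gamma\bs\M$ is definable, and $\hY$ is bounded along it}.

We use the basic geometry of definable sets freely \cite{DM}, including the finiteness of the volume of a bounded definable set. We also use the following results.

\begin{enumerate}
\item[(A)] A closed definable analytic set has finitely many irreducible components. These components and its singular locus are definable. A definable set which is closed and analytic in the complement of an analytic set has analytic closure. In particular, closed definable analytic subsets of algebraic varieties are algebraic, and definable holomorphic functions on $\Delta^*$ are meromorphic at $0$ \cite{PS}.
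\item[(B)] Admissible period maps are definable \cite{BKT}, \cite{BBKT}. This is proved on punctured polydisks, so it holds for any compactified base.
\item[(C)] The closure of the image of an admissible period map from an algebraic variety is a quasi-projective variety, embedded definably as a closed analytic subset \cite{BBT1}, \cite[Theorem 1.1]{BBT2}.
\item[(D)] Let $H$ be a polarized variation of weight $-1$ on a smooth algebraic variety. Given admissible extensions of $\Z(0)$ by $H$ and of $H$ by $\Z(1)$, the $\C^*$-torsor of biextensions is algebraic, compatibly with its definable structure \cite[Theorem 241]{BPJ}, \cite[\S2]{BBT2}.
\item[(E)] A finite unramified definable covering of a smooth algebraic variety is algebraic, compatibly with its definable structure. This is Riemann's existence theorem; the comparison is definable because it is so over each simplex of a definable triangulation.
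\end{enumerate}

We call an irreducible definable analytic set $Z$ \emph{dominated} if there are a smooth connected algebraic variety $S$ and a definable holomorphic map $S\to Z$ whose image has non-empty interior.

\section{Definable Variations}

Let $F(z)$, $z=x+iy$, be the lifted period map of a graded-polarized real variation on $\Delta^*$ with unipotent monodromy. Write $s=e^{2\pi iz}$, $F(z+1)=e^NF(z)$ and $\psi(s)=e^{-zN}F(z)$. In this section we prove the following local form of Theorem I.

\begin{theorem}\label{local}
Suppose that $\psi:\Delta^*\to\check\M$ is meromorphic at $0$, and that $\hY(F(z))$ is bounded for $0\le x\le1$, $y\ge1$. Then the variation is admissible.
\end{theorem}

The restriction of a definable period map to a small punctured disk at infinity satisfies both hypotheses, by \S2. Theorem I therefore follows from Theorem \ref{local} and (B).

\begin{proof}
Let the weights lie in $[a,b]$. We argue by induction on $k=b-a$, the case $k=0$ being Schmid's theorem. The hypotheses pass to $V'=W_{b-1}$ and $V''=V/W_a$, so these are admissible. The endomorphisms of $(V,W)$ which induce zero on both form the abelian ideal
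\[
H=\Hom(\Gr^W_b,\Gr^W_a),
\]
of weight $-k$. Two filtrations in $\check\M$ agree on $V'$ and $V''$ exactly when they differ by an element of $\exp H_\C$.

\smallskip
\emph{The limiting Hodge filtration.}
The filtrations induced by $\psi(s)$ on $V'$ and $V''$ extend over $0$. Lifting adapted holomorphic frames from $V''$ to $V$, we obtain a holomorphic map $\psi_0:\Delta\to\check\M$ which induces the same filtrations. Put $F_\infty=\psi_0(0)$. Near $0$ we have $\psi=e^{\alpha}\psi_0$, where $\alpha(s)$ is meromorphic with values in a complement of $F^0_\infty H$. Lemma \ref{L} gives
\begin{equation}\label{shift}
\hY(F(z))=\hY(e^{zN}\psi_0(s))+kL_{F(z)}\big(e^{z\ad N}\alpha(s)\big).
\end{equation}

Both $\hY(e^{zN}F)$ and $L_{e^{zN}F}$ are smooth semi-algebraic functions of $(x,y,F)$. By the Nilpotent Orbit Theorem for $\Gr^W$, their domain is an open semi-algebraic set containing $[0,1]\times[y_0,\infty)\times\{F_\infty\}$. Semi-algebraic functions of $y$ grow at most polynomially. So for some $C$ the domain contains all $F$ within $y^{-C}$ of $F_\infty$, and there the two functions and their derivatives have polynomial growth in $y$. Consequently, replacing $\psi_0(s)$ by $F_\infty$ changes them by exponentially small amounts.

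Suppose that $\alpha=s^{-m}(\alpha_0+O(s))$ with $m>0$ and $\alpha_0\ne0$. Divide \eqref{shift} by $e^{2\pi my}$, and take $x=0$ and $x=1/(4m)$. We find that
\[
L_{e^{iyN}F_\infty}(e^{iy\ad N}\alpha_0)
\quad\text{and}\quad
L_{e^{iyN}F_\infty}(i\,e^{iy\ad N}\alpha_0)
\]
are exponentially small. Being semi-algebraic in $y$, they vanish for large $y$. By \eqref{kerL}, $\alpha_0\in F^0_\infty H$, a contradiction.

Thus $\psi$ extends to $\Delta$, and we may take $\psi_0=\psi$. The same estimate shows that
\begin{equation}\label{bounded}
\hY(e^{iyN}F_\infty)=O(1).
\end{equation}

\smallskip
\emph{The relative weight filtration.}
The relative weight filtrations of $V'$ and $V''$ agree on $W_{b-1}/W_a$, so both are induced by some real filtration of $V$. Let $T$ be a real grading of such a filtration which preserves $W$. Write $N=\sum_{j\le m}N_j$ according to the eigenvalues of $\ad T$. If we can take $m\le-2$ for some $T$, the filtration graded by $T$ is the relative weight filtration. Suppose that we cannot, and choose the filtration and $T$ so that $m\ge-1$ is minimal.

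For $j\ge-1$, the component $N_j$ vanishes on $V'$ and $V''$, so it lies in $H$. The eigenspaces $H_j$ of $\ad T$ split the monodromy weight filtration of $H$, centered at $-k$. Put $\nu=\ad N_{-2}$ and $d=m+k\ge0$. Then $\nu^d$ is injective on $H_m$, and the Lefschetz decomposition gives
\[
N_m=h+\nu g,\qquad h\in P:=H_m\cap\ker\nu^{d+1},\quad g\in H_{m+2},
\]
with $h$ and $g$ real. Since $e^gNe^{-g}=N-[N,g]$, replacing $T$ by $e^{-g}Te^g$ reduces us to the case $N_m=h$. By minimality, $h\ne0$.

The filtration graded by $T$ forms with $F_\infty$ a mixed Hodge structure on each $\Gr^W_j$. It therefore does so on $V$, and the $W_j$ are substructures. Hence, with $t=y^{T/2}$, the filtration $tF_\infty$ converges to a $T$-invariant filtration $\hat F$, which induces on each $\Gr^W_j$ the associated graded of the limit mixed Hodge structure. By \cite[(3.12)]{CKS}, $F_o=e^{iN_{-2}}\hat F$ forms a mixed Hodge structure with $W$.

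Now
\[
y\,tNt^{-1}=N(y)+y^{1+m/2}h(y),\qquad N(y)\to N_{-2},\quad H\ni h(y)\to h .
\]
Because $H$ is an abelian ideal,
\[
t\,e^{iyN}F_\infty=\exp\big(y^{1+m/2}\beta(y)\big)\,e^{iN(y)}\,tF_\infty,
\qquad
\beta(y)=i\int_0^1e^{i\tau\ad N(y)}h(y)\,d\tau .
\]
Let $\beta=\lim\beta(y)=i\int_0^1e^{i\tau\nu}h\,d\tau$. By Lemma \ref{L},
\[
t\,\hY(e^{iyN}F_\infty)\,t^{-1}=O(1)+k\,y^{1+m/2}\big(L_{F_o}(\beta)+o(1)\big).
\]
By \eqref{bounded}, the components of degree $\le m$ of the left side are $O(y^{m/2})$. As $1+m/2>0$, the components of degree $\le m$ of $L_{F_o}(\beta)$ vanish. But $\beta$ lies in the complexification of $\sum_j\nu^jP$, which is a real Hodge substructure of $(H,F_o)$ concentrated in degrees $\le m$. Hence $L_{F_o}(\beta)=0$.

By \eqref{kerL} we have $\beta\in F_o^{1-k}$, that is,
\[
\int_0^1e^{-i\tau\nu}h\,d\tau\in\hat F^{1-k}.
\]
Since $\hat F$ is $T$-invariant, $\nu^dh\in\hat F^{1-k}$. This vector is real and has weight $m-2d=-2k-m<2(1-k)$, so it is zero. This contradicts the injectivity of $\nu^d$ on $H_m$.
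\end{proof}

\section{Pure Subvarieties}

In this section $D$ is any Mumford--Tate domain of direct sums of polarized Hodge structures on $V$, and $r=\dim V$. We prove the following statement, which gives Theorem II by (C).

\begin{theorem}\label{pure}
Every closed, irreducible, horizontal, definable analytic subset $Z\subset\Gamma\bs D$ is dominated.
\end{theorem}

Let $n=\dim Z$, which we may assume positive. Let $\V$ be the flat bundle, with its Hodge metric and Higgs field $\theta$. The flat connection $\nabla$ differs from a metric connection by $\theta+\theta^*$. The Hodge norm gives $D$ a complete invariant hermitian metric $\omega$, equal to $|\theta|^2$ on horizontal vectors. On a horizontal submanifold, $\omega$ is a positive multiple of the curvature of $\lambda=\bigotimes_p\det F^p$ \cite{Gr}. It is therefore K\"ahler there, and $\operatorname{Ric}\omega\le-c\,\omega$ for some $c>0$ \cite{Lu}.

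Let $\mathbb G\to D$ be the bundle of horizontal complex $n$-planes, and let $\Omega\ge\omega$ be an invariant hermitian metric on $\mathbb G$. We pull $\Omega$ back to $Z_{\rm reg}$ by the Gauss map.

\begin{lemma}\label{volume}
$\int_{Z_{\rm reg}}\Omega^n<\infty$.
\end{lemma}

\begin{proof}
A Siegel set of $D$ maps into finitely many Siegel sets in the space of metrics on $V_\R$ \cite{Orr}, \cite{BKT}. So $Z_{\rm reg}$ is a finite union of definable open sets, each lifting to a definable complex submanifold $A\subset\mathbb G$ of the following kind. In some basis of $V_\Q$, the Hodge norm along $A$ is $|gv|$, where
\[
g=\operatorname{diag}(e^{t_1},\dots,e^{t_r})\,u,\qquad \tau_i:=t_{i+1}-t_i\ge-C,
\]
the matrix $u$ is bounded, unipotent and upper triangular, and $\sum t_i$ is constant.

A point of $A$ is determined by $t$, $u$ and $\kappa$, where $\kappa$ is the image under $g$ of the Hodge flag and of the plane $\theta(TZ)\subset\End V_\C$. It ranges in a compact real algebraic manifold, which we embed in Euclidean space. By invariance, $\Omega$ is equivalent to
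\begin{equation}\label{metric}
\sum_i dt_i^2+\sum_{l<m}\eta_{lm}^2+\sum_jd\kappa_j^2,
\qquad \eta_{lm}=e^{t_l-t_m}(du\,u^{-1})_{lm}.
\end{equation}

Put $b_i=t_1+\dots+t_i$, and say that $\eta_{lm}$ \emph{crosses} $i$ if $l\le i<m$. We claim that on each tangent space of $A$,
\begin{equation}\label{cross}
\|db_i\|\le C\max\{\|\eta_{lm}\|:\ \eta_{lm}\text{ crosses }i\}.
\end{equation}
In the orthonormal frame given by $g$, the symmetric part of $dg\,g^{-1}$ is $-(\theta+\theta^*)$. Taking $(1,0)$-parts gives $\theta_{ll}=-\partial t_l$ and $\theta_{lm}=\theta_{ml}=-\frac12\eta^{1,0}_{lm}$. Let $\Pi$ be the projection on the first $i$ vectors, and let $\mathsf p$ act on $V^{p,q}$ as multiplication by $p$. Horizontality gives $\theta=[\theta,\mathsf p]$, whence
\[
-\partial b_i=\tr(\Pi\theta)=\tr(\mathsf p\,[\Pi,\theta]).
\]
The operator $\mathsf p$ is bounded, and $[\Pi,\theta]$ involves only entries which cross $i$. Since the tangent space is complex, \eqref{cross} follows.

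Divide $A$ into finitely many definable parts, on each of which an ordering $\tau_{i_1}\ge\dots\ge\tau_{i_{r-1}}$ holds. Interpolate the function $i\mapsto b_i$ piecewise linearly at the nodes $0,r,i_1,\dots,i_{s-1}$, and let $c_s$ be $b_{i_s}$ minus the interpolated value at $i_s$. The $c_s$ arise from the $b_{i_s}$ by a triangular substitution, so the $dc_s$ may replace the $dt_i$ in \eqref{metric}. The second differences of $b$ are the $\tau_i$. Thus $c_s$ is a linear combination of $\tau_{i_s},\tau_{i_{s+1}},\dots$, and
\begin{equation}\label{size}
|c_{s'}|\le C(1+|\tau_{i_s}|)\qquad(s'\ge s).
\end{equation}
The map $\Phi=(\arctan c,\,u,\,\kappa)$ is injective, bounded and definable, so its image has finite volume. It suffices to bound $\Omega^n$ by a constant times the volume element of $\Phi$.

Fix a small $\epsilon>0$. At a given point, let $s$ be the least index for which some form $\eta$ crossing $i_s$ has norm $\ge\epsilon$. By \eqref{cross}, $\|dc_{s'}\|\le C\epsilon$ for $s'<s$. These terms can therefore be dropped from \eqref{metric} without changing its equivalence class. From the remaining forms we can select $2n$, beginning with $\eta$, whose exterior product has norm bounded below by a positive constant independent of the point.

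Express the selected forms in terms of $d\Phi$. The coefficients of $\eta$ are $O(e^{-\tau_{i_s}})$. Those of the $dc_{s'}$ are $O(1+\tau_{i_s}^2)$ by \eqref{size}, and all others are bounded. Their product is bounded, as required. If there is no such $s$, we drop all the $dc_{s'}$ and conclude in the same way.
\end{proof}

Let $X\to Z$ be a resolution, isomorphic over $Z_{\rm reg}$, on which the Gauss map is holomorphic. The tangent bundle of $X$ maps to the pull-back $\mathcal T$ of the tautological bundle of $\mathbb G$. Let $E$ be the divisor of the determinant of this map. It lies over $Z_{\rm sing}$, and only finitely many of its components have images of dimension $n-1$. Lemma \ref{volume}, applied to $Z$ and to the components of $Z_{\rm sing}$, gives
\begin{equation}\label{mass}
\int_X\omega^n<\infty,\qquad\int_X(\Omega+[E])\wedge\omega^{n-1}<\infty .
\end{equation}

Let $\mathcal E$ be a bundle on $X$ formed from $\V$, $\lambda^{\pm1}$ and $T^*X$ by tensor and exterior products. Over $Z_{\rm reg}$ it has a metric, induced by $\omega$ and the Hodge metric, with Chern connection $\mathsf D$. Call a holomorphic section $\sigma$ of $\mathcal E$ over $X$ \emph{moderate} if $\log^+|\sigma|\in L^2(\omega^n)$. Sums and products of moderate sections are moderate. Fix $x_0\in Z_{\rm reg}$.

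\begin{lemma}\label{moderate}
Let $\sigma\neq0$ be moderate.
\begin{enumerate}
\item[(i)] $\log^+|\mathsf D\sigma|\in L^2(\omega^n)$.
\item[(ii)] If $\mathcal E=K_X^a\otimes\lambda^b$, the order of $\sigma$ at $x_0$ is at most $C(a+|b|)$, with $C$ independent of $\sigma$, $a$ and $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $T^*X$ by $\mathcal T^*$ in the formation of $\mathcal E$. Then $\sigma$ becomes a meromorphic section, with poles bounded by a multiple of $E$, of a smooth hermitian bundle whose curvature is bounded by a multiple of $\Omega$. For $v=\log(\epsilon+|\sigma|^2)$ it follows that
\[
dd^cv+\Theta\ge0,\qquad\Theta=C_{\mathcal E}(\Omega+[E]).
\]
Here $C_{\mathcal E}$ is independent of $\sigma$ and $\epsilon>0$, and is $O(a+|b|)$ in case (ii).

Since $Z$ is closed, the distance function of $\Gamma\bs D$ provides compactly supported cut-off functions $\chi\nearrow1$ on $X$ with $|d\chi|\le1$. Put $\rho(v)=\frac32+\frac1\pi\arctan v$. Integration by parts, justified at the poles of $v$ by truncating $\rho$, and the Cauchy--Schwarz inequality give
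\[
\int\chi^2\rho(v)\,dd^cv\wedge\omega^{n-1}
\le\int\frac{\rho(v)^2}{\rho'(v)}\,d\chi\wedge d^c\chi\wedge\omega^{n-1}
\le C\int_{\operatorname{supp}d\chi}(1+v^2)\,\omega^n .
\]
The last term tends to $0$, because $v\in L^2$. As $1\le\rho\le2$, we obtain
\begin{equation}\label{fmt}
\int_X(dd^cv+\Theta)\wedge\omega^{n-1}\le2\int_X\Theta\wedge\omega^{n-1}<\infty .
\end{equation}

For $\epsilon=1$ the integrand dominates a positive multiple of $|\mathsf D\sigma|^2(1+|\sigma|^2)^{-2}\omega^n$. So $|\mathsf D\sigma|/(1+|\sigma|^2)\in L^2$, which proves (i). In case (ii), let $\epsilon\to0$. Then \eqref{fmt} bounds the volume of the divisor of $\sigma$ in a fixed ball around $x_0$, and Lelong's inequality bounds its multiplicity.
\end{proof}

\begin{lemma}\label{sections}
Given finitely many points of $Z_{\rm reg}$, for all large $m$ the bundles $K_X\otimes\lambda^m$ and $K_X\otimes\lambda^m\otimes F^p$ have moderate sections with prescribed $1$-jets at these points.
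\end{lemma}

\begin{proof}
The manifold $Z_{\rm reg}$ has a complete K\"ahler metric, namely
\[
\omega+\sum_j\epsilon_j\,dd^c(\chi_j^2\psi_j),\qquad\psi_j=1/\log(-\log|f_j|^2).
\]
Here the $f_j$ are small local systems of equations for $Z_{\rm sing}$, the $\chi_j$ are locally finite cut-off functions covering it, and the $\epsilon_j$ are sufficiently small. Indeed, $\psi_j$ is bounded, $d\psi_j\wedge d^c\psi_j\le dd^c\psi_j$, and $dd^c\psi_j$ puts $Z_{\rm sing}$ at infinite distance.

The curvature of $F^p$ is bounded by a multiple of $\omega$. Use a compactly supported weight with logarithmic poles at the given points. For large $m$, the $L^2$ estimates of \cite{De} give square integrable holomorphic $n$-forms on $Z_{\rm reg}$, with values in $\lambda^m$ or $\lambda^m\otimes F^p$, having the required jets. Such forms extend holomorphically to $X$, and they are moderate.
\end{proof}

Let $\mathcal K$ be the field of quotients of two moderate sections of one and the same bundle $K_X^a\otimes\lambda^b$. Take $\mathcal L=K_X\otimes\lambda^m$ with $m$ large. Choose moderate sections $\sigma_0,\dots,\sigma_n$ of $\mathcal L$ such that $\sigma_0(x_0)\ne0$ and the $f_i=\sigma_i/\sigma_0$ are coordinates at $x_0$.

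\begin{lemma}\label{siegel}
$\mathcal K$ is a finite extension of $\C(f_1,\dots,f_n)$.
\end{lemma}

\begin{proof}
Let $g=\tau/\tau_0\in\mathcal K$, and let $P$ be a polynomial of degree $\le k$ in $f$ and $\le l$ in $g$. The section $\sigma_0^k\tau_0^lP(f,g)$ is moderate. Unless it is zero, its order at $x_0$ is at most $C_0k+C_gl$, with $C_0$ independent of $g$. Vanishing to higher order imposes $C_0^nk^n/n!+O(k^{n-1})$ conditions, while $P$ has $(l+1)k^n/n!+O(k^{n-1})$ coefficients. Fixing $l\ge C_0^n$ and letting $k$ grow, we see that $g$ has degree at most $l$ over $\C(f)$. This bound is independent of $g$, so the primitive element theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}]
Choose moderate sections $v_1,\dots,v_r$ of the bundles $\mathcal L\otimes F^p$ which form at $x_0$ a basis adapted to $F$. Put $e_j=v_j/\sigma_0$ and write
\[
\nabla e_j=\sum_{i,l} a_{ijl}\,df_i\otimes e_l .
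\]
The connection $\nabla$ differs from the Chern connection of $\V$ by a bounded term. So the holomorphic sections $\sigma_0^3\nabla e_j$ and $\sigma_0^2\,df_i\otimes v_l$ of $\mathcal L^3\otimes T^*X\otimes\V$ are moderate, by Lemma \ref{moderate}(i). Since $\det\V$ is trivial, Cramer's rule shows that $a_{ijl}\in\mathcal K$.

Let $S$ be a smooth affine model of $\mathcal K$ on which the $f_i$ and $a_{ijl}$ are regular. It carries a filtered flat bundle whose pull-back under the meromorphic map $f:X\dashrightarrow S$ is generically $(\V,\nabla,F)$. Let $Z^\circ\subset Z_{\rm reg}$ be the dense Zariski open set on which this holds and $f$ is a local biholomorphism into $S$. By Lemma \ref{sections}, any two points of $Z^\circ$ are separated by an element of $\mathcal K$ holomorphic at both. So $f$ is injective on $Z^\circ$.

Parallel transport gives a holomorphic map $\phi$ from the universal cover $\tilde S$ to a flag variety. Normalize it to agree, near one point, with a lift of $f^{-1}$ to $D$. By analytic continuation, $\phi$ is a horizontal map into the compact dual $\check D$. Let $O$ be the component of $\phi^{-1}(D)$ which contains that point. Since $Z$ is closed and analytic, $\phi$ induces a map
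\[
\varpi:O\to Z,
\]
and $f\circ\varpi$ is the covering projection on the dense open set $\varpi^{-1}(Z^\circ)$.

We claim that $O=\tilde S$. Otherwise, take $p\in\partial O$ and a small ball $B$ around $p$ which maps injectively to $S$. The set $O\cap B$ is semi-analytic, and $\varpi$ is injective on it outside a set of measure zero. Hence
\begin{equation}\label{finite}
\int_{O\cap B}\phi^*\omega^n<\infty .
\end{equation}

Suppose first that $B\setminus O$ has real dimension $\le2n-2$. Then some punctured disk centered at $p$ lies in $O$. A horizontal map $\Delta^*\to D$ extends to a map $\Delta\to D$ \cite[\S9]{Gr}. So $p\in O$, a contradiction.

In the remaining case, $\partial O$ contains a piece of a smooth real analytic hypersurface $\{t=0\}$, with $O$ containing the side $t>0$. The Hodge projections are rational functions of $F$ and $\bar F$. So the coefficients of $\phi^*\omega$ are quotients of real analytic functions on $B$. Near a general point of the hypersurface, $\det\phi^*\omega$ is therefore $t^a$ times a unit, with $a\in\Z$. By \eqref{finite}, $a\ge0$. The bound on the Ricci curvature gives
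\[
0\le c\,\phi^*\omega\le i\partial\bar\partial\log\det\phi^*\omega
=a\Big(\frac{i\partial\bar\partial t}{t}-\frac{i\partial t\wedge\bar\partial t}{t^2}\Big)+O(1).
\]
In the normal direction this excludes $a>0$. Thus $a=0$, and $\phi^*\omega$ is bounded. Since $D$ is complete, $\phi$ then maps these boundary points into $D$, again a contradiction. This proves the claim.

As $f$ is injective on $Z^\circ$, the map $\varpi:\tilde S\to Z$ is invariant under deck transformations. It descends to a period map $S\to Z$ whose image has non-empty interior. This map is definable by (B).
\end{proof}

\section{Mixed Subvarieties}

Here we prove the following statement, and then deduce Theorems III and IV.

\begin{theorem}\label{mixed}
Every closed, irreducible, horizontal, definable analytic subset $Z\subset\Gamma\bs\M$ is dominated.
\end{theorem}

We begin by adapting the period space to $Z$. Identify $V$ with $\Gr^WV$ by a rational grading $Y_0$. Let $\mathbf M$ be the generic Mumford--Tate group of $\Gr F$ on a local lift of $Z_{\rm reg}$. Let $D^\flat\subset D$ be the corresponding Mumford--Tate domain, and $\M^\flat\subset\M$ its preimage. Choose an arithmetic subgroup $\Gamma^\flat=\Gamma_U\rtimes\Gamma_0\subset\Gamma$ of $U\rtimes\mathbf M^{\rm der}$ which preserves $\M^\flat$.

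The immersion $\Gamma^\flat\bs\M^\flat\to\Gamma\bs\M$ is definable \cite[\S6]{BBKT}. Some irreducible component of the preimage of $Z$ has image with non-empty interior in $Z$, and contains the chosen local lift. We replace $Z$ by this component. Call a point \emph{generic} if $\Gr F$ has Mumford--Tate group $\mathbf M$ there. Such points are now dense in $Z$.

Decompose $\Gr^W_{-k}\fu=H'_k\oplus H''_k$ under $\mathbf M$, where $H'_k$ is the largest rational subrepresentation contained in $F^{-1}$. Then:
\begin{itemize}
\item $H'_1$ has types $(-1,0)$ and $(0,-1)$, $H'_2$ has type $(-1,-1)$, and $H'_k=0$ for $k\ge3$;
\item at a generic point, $H''_k$ has no non-zero rational Hodge substructure contained in $F^{-1}$.
\end{itemize}
Refine the weight filtration of $\fu$ to a chain of ideals $\fu=\fu_0\supset\fu_1\supset\cdots$ with successive quotients $H'_1,H''_1,H'_2,H''_2,H''_3,\dots$, and put
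\[
B_j=\Gamma^\flat\exp(\fu_{j,\C})\bs\M^\flat .
\]
These manifolds form a tower from $B_0=\Gamma_0\bs D^\flat$ up to $\Gamma^\flat\bs\M^\flat$. The floor $B_{j+1}\to B_j$ is a torsor under the family of groups
\[
J(H)=H_\C/(F^0+H_\Z),\qquad H=\fu_j/\fu_{j+1}.
\]
We call the floor \emph{abelian} if $H=H'_1$, \emph{toric} if $H=H'_2$, and \emph{rigid} if $H=H''_k$.

By Lemma \ref{L}, the class of $\hY$ modulo $\fu_j$ is invariant under $\exp\fu_{j,\C}$. It gives $B_j$ a definable structure as in \S2, for which the projections are definable. Over a relatively compact ball in $B_j$, a holomorphic section identifies the floor with $J(H)$, and a fundamental set is obtained by bounding $L(\alpha)$, for $\alpha\in H_\C/F^0$. The horizontal distribution descends to each $B_j$. It is invariant under the action of $H_\C$, and by strictness its vertical part is $F^{-1}H/F^0H$.

\begin{lemma}\label{fibre}
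In the fiber of a rigid floor over a generic point, every closed, horizontal, definable analytic subset is finite.
\end{lemma}

\begin{proof}
Let $C\subset J(H)$ be such a set. We may assume that it is irreducible and contains $0$. Put $E=F^{-1}H/F^0H$.

If $k=1$, then $C$ is compact and generates a subtorus tangent to $E$ (compare \cite[\S2]{BBT2}). The lattice of this subtorus spans a Hodge substructure contained in $F^{-1}$, so it is zero.

If $k\ge2$, a rational vector in $F^{-1}$ spans a Hodge substructure, so $H_\Z\cap F^{-1}=0$. Thus $E$ maps injectively onto the horizontal leaf which contains $C$, and $C$ lifts to a closed analytic subset of $E$. By the lifting property of \S2, this subset is definable and $L$ is bounded on it. It is algebraic by (A). If it had positive dimension, its asymptotic cone would contain a complex line. Then $L$ would vanish on that line, contrary to \eqref{kerL}.
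\end{proof}

\begin{lemma}\label{thin}
Let $J\to B$ be the pull-back of a floor to a definable complex manifold $B$. Let $A\subset J$ be a closed, irreducible, definable analytic set of dimension $d$. Then the set $P\subset B$ of points near which $A\to B$ is not proper is closed, definable, and of real dimension at most $2d-2$.
\end{lemma}

\begin{proof}
Only the dimension needs proof, and the question is local on $B$. Trivialize $H_\C/F^0$, with fiber coordinates $w_1,\dots,w_e$. Let $\tilde A$ be the preimage of $A_{\rm reg}$ in an open fundamental set of $B\times\C^e$. Then $P$ is contained in the projection of the union of the sets
\[
P_i=\operatorname{closure}(\tilde A)\cap\{w_i=\infty\}\subset B\times(\mathbb P^1)^e .
\]
These lie in the frontier of $\tilde A$, so $\dim P_i\le2d-1$.

Suppose that equality holds for some $i$. By Whitney stratification and \cite{Pa}, near a general point of $P_i$ the set $\tilde A$ contains the interior of a $C^1$ manifold with boundary $P_i$. The tangent space at this point is a limit of complex subspaces, hence is complex. Projection onto it identifies the manifold with one side of a $C^1$ hypersurface in $\C^d$. The function $1/w_i$ is holomorphic and non-zero on this side, and tends to $0$ along the hypersurface. Its extension by zero contradicts Rad\'o's theorem.
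\end{proof}

Let $Z_j$ be the closure of the image of $Z$ in $B_j$. It is definable.

\begin{lemma}\label{down}
Each $Z_j$ is an irreducible horizontal analytic set.
\end{lemma}

\begin{proof}
We use descending induction on $j$. It is enough to prove analyticity, since the other two properties are then inherited from $Z_{j+1}$.

An abelian floor is proper, and Remmert's theorem applies. A toric floor is locally $B\times(\C^*)^e$, with the usual definable structure. The closure of $Z_{j+1}$ in $B\times(\mathbb P^1)^e$ is analytic by (A), and Remmert's theorem applies to this closure.

For a rigid floor, $Z_{j+1}\to B_j$ is generically finite by Lemma \ref{fibre}. Let $d=\dim Z_{j+1}$, and let $P$ be as in Lemma \ref{thin}. Then $Z_j\setminus P$ is analytic of pure dimension $d$ in $B_j\setminus P$, and it is dense in $Z_j$. Since $P$ has $(2d-1)$-dimensional measure zero, $Z_j$ is analytic by Shiffman's theorem \cite{Sh}.
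\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
By Lemma \ref{down} and Theorem \ref{pure}, $Z_0$ is dominated. Suppose that $S\to Z_j$ dominates $Z_j$. We show that $Z_{j+1}$ is dominated.

Let $J\to S$ be the pull-back of the floor $B_{j+1}\to B_j$. The maps from $S$ and from $Z_{j+1}$ are submersive over a common open subset of $Z_j$, at suitable points. So the closed definable analytic set $S\times_{B_j}Z_{j+1}\subset J$ has an irreducible component $A$ whose images in $S$ and in $Z_{j+1}$ both have non-empty interior. It suffices to show that a non-empty open subset of $A$ is an algebraic variety, compatibly with its definable structure.

\smallskip
\emph{The abelian floor.}
Here $H$ is a polarizable variation of types $(-1,0)$ and $(0,-1)$, and $Y_0$ provides a zero section. So $J\to S$ is an abelian scheme. The tautological extension of $\Z(0)$ by $H$ on $J$ is geometric, hence admissible. By (B), the algebraic and definable structures of $J$ agree. Thus $A$ is algebraic by (A).

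\smallskip
\emph{The toric floor.}
The space $\fu+\Q Y_0$ is a mixed Hodge substructure of $\End V$ at every point of $\M^\flat$. Let $\chi$ be a non-zero rational linear form on $\Gr^W_{-2}\fu$ which vanishes on $H''_2$. Dividing $\fu+\Q Y_0$ by $W_{-3}$ and by $\ker\chi$ gives a biextension, with graded pieces $\Q(0)$, $\Gr^W_{-1}\fu$ and $\Q(1)$. Fix a $\Gamma^\flat$-invariant lattice in it.

This biextension depends only on the point of $B_3$. Its classifying map is definable, since its canonical grading is $\ad\hY$. Its two underlying extensions depend only on the point of $B_2$. On $S$ they are variations with definable period maps, so they are admissible by Theorem I. By (D), the corresponding torsor $\mathcal B_\chi\to S$ is algebraic.

An element $\alpha\in H'_{2,\C}$ moves the biextension by $\chi([\alpha,Y_0])=2\chi(\alpha)$. As $\chi$ runs through a basis, we therefore obtain a finite unramified definable covering from $J$ to the fiber product of the $\mathcal B_\chi$ over $S$. So $J$ is algebraic by (E), and $A$ is algebraic by (A).

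\smallskip
\emph{A rigid floor.}
By Lemma \ref{fibre}, $A\to S$ has finite fibers over generic points. Hence $\dim A=\dim S=:d$. Let $P\subset S$ be as in Lemma \ref{thin}. We shall show that $P$ lies in a proper algebraic subvariety. After removing that subvariety, $A\to S$ is proper. The locus over which it is not an unramified covering is then analytic and definable, hence algebraic, and (E) finishes the proof.

If $k=1$, then $P$ is empty. So let $k\ge2$. The points of $A$ which are not isolated in their fibers form a definable analytic set, lying over non-generic points. By \cite{CDK}, the non-generic points of $S$ form a countable union of proper algebraic subvarieties. Baire's theorem, applied to each of the finitely many components of our analytic set, shows that the fibers of $A$ are finite outside one proper algebraic subvariety $S_1$.

There is a closed definable set $\Sigma\supset P$, of real dimension $\le2d-2$, outside which $A\to S$ is an unramified covering of some degree $\mu$. For each $p\in P$ choose a closed holomorphic disk $\Delta_p$, centered at $p$, which meets $\Sigma$ only at $p$. A small disk in a general line of a definable chart will do, and the choice can be made definably in $p$.

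Lift $\Delta_p\to B_j$ to a holomorphic map $F_0$ into $\exp(\fu_{j+1,\C})\bs\M^\flat$. After the base change $s\mapsto s^{\mu!}$, each of the $\mu$ sheets of $A$ over $\Delta_p^*$ takes near $0$ the form
\[
\exp\big(zh+\alpha(s)\big)F_0(s),\qquad h\in H_\Z,\quad s=e^{2\pi iz},
\]
where $\alpha$ is holomorphic on $\Delta^*$, with values in a complement of $F^0H_p$. By definability, $\alpha$ is meromorphic and $L(zh+\alpha(s))$ is bounded on vertical strips. Thus $L(\alpha(s))=O(y)$. As in \S3, \eqref{kerL} shows that $\alpha$ has no pole.

The $z$-derivative of the sheet is horizontal. After translation by $\exp(-zh-\alpha(s))$, it converges to the vertical vector $h$ at $F_0(0)$. Therefore
\[
h\in H_\Z\cap F^{-1}H_p .
\]
For $k\ge3$ this forces $h=0$. For $k=2$ it says that $h$ is a Hodge class at $p$.

The classes $h$ which occur have bounded norm. Indeed, the preimages in $A$ of the circles $\partial\Delta_p$ give a definable family of loops in $B_{j+1}$. Each loop can be cut into a bounded number of arcs which lift to the fundamental set. Its monodromy is thus conjugate to a word of bounded length in a fixed finite set. So the $h$ lie in finitely many $\Gamma_0$-orbits.

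By \cite{CDK}, the points of $S$ at which $H$ has a non-zero integral Hodge class of such bounded norm form an algebraic subvariety $S_2$. It is a proper subvariety, because the floor is rigid.

Suppose that $p\in P\setminus(S_1\cup S_2)$. Then $h=0$ on all $\mu$ sheets, so they all converge to points of the finite fiber $A_p$. Near each of these points, $A$ is a finite branched covering of a small ball around $p$. The degrees of these coverings add up to at least $\mu$, because they contain all the sheets over $\Delta_p^*$ near $p$. They therefore contain the whole of $A$ over the complement of $\Sigma$ in the ball, and by density over the ball itself. So $A\to S$ is proper near $p$, a contradiction. Hence $P\subset S_1\cup S_2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem III]
Clearly (b) implies (c), and (c) implies (a) by (B). Assume (a), and apply Theorem \ref{mixed} to each component of $Z$. We obtain a smooth algebraic variety $S$ and a definable period map $S\to Z$ whose image has non-empty interior in every component. This map is admissible by Theorem I. By (C), the closure of its image is analytic, hence equal to $Z$, and is quasi-projective. The inclusion of this variety in $\Gamma\bs\M$ is definable, so the tautological variation on it is admissible, again by Theorem I.
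\end{proof}

\begin{proof}[Proof of Theorem IV]
The period map $\varphi$ is definable by (B). By (A), the closure of its graph in $\bar X\times\Gamma\bs\M$ is analytic. This closure is proper over $\Gamma\bs\M$, so $Z=\overline{\varphi(X)}$ is a closed, horizontal, definable analytic set. By Theorem III it is quasi-projective, with admissible tautological variation. A second application of (A), to the graph in $\bar X\times\bar Z$ for a projective closure $\bar Z$, shows that $\varphi:X\to Z$ is meromorphic on $\bar X$.
\end{proof}

\section*{Appendix. The linear part of the $sl_2$-splitting}

For a real mixed Hodge structure $(F,W)$, let $\Lambda\subset\End V_\C$ be the sum of the Deligne components of types $(p,q)$ with $p,q<0$. There is a unique real $\delta\in\Lambda$ such that $e^{-i\delta}F$ is split over $\R$. By definition, $\hY(F)$ is the grading of the split structure $e^\zeta e^{-i\delta}F$, where $\zeta$ is real and is given by a universal Lie polynomial in the Hodge components of $\delta$ \cite{CKS}, \cite{KNU}.

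We use the following theorem of Deligne \cite[Theorem 2.18]{BP}: \emph{if $(e^{zN}F,W)$ is an admissible nilpotent orbit whose limit mixed Hodge structure is split over $\R$, then $\hY(e^{iN}F)$ has type $(0,0)$ for the limit.}

\begin{proof}[Proof of Lemma \ref{L}]
The congruence can be tested on the subquotients $W_b/W_{b-k-1}$. So we may assume that $W_{-k-1}\End V=0$. Then $H=W_{-k}\End V$ is central in $\fu$. Write
\[
\alpha=a+i\ell+f,\qquad a\in H_\R,\quad\ell\in H_\R\cap\Lambda,\quad f\in F^0H .
\]
The element $e^f$ fixes $F$, and $e^a$ adds $[a,\hY]=ka$ to $\hY$. The element $e^{i\ell}$ replaces $\delta$ by $\delta+\ell$ and leaves $e^{-i\delta}F$ unchanged. As $H$ is central, it adds to $\zeta$ the linear part of the universal polynomial, evaluated at $\ell$. This linear part multiplies each Hodge component by a universal scalar.

The asserted formula therefore holds with
\[
L(\alpha)=\sum_{p<0}\big(c_{p,q}\alpha^{p,q}+\overline{c_{p,q}\alpha^{p,q}}\big)
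\]
for universal complex numbers $c_{p,q}$, and $L$ is the identity on $H_\R$. Thus $c_{p,q}=1$ for $q\ge0$, and $c_{p,q}+\overline{c_{q,p}}=1$ for $p,q<0$.

To determine the remaining constants we use an example, in the polynomial model of \cite[Lemma 4.23]{KP}. Let $d=k-2\ge0$, and let $H$ be the space of binary forms of degree $d$ in $u,v$, placed in weight $-k$. Put $V=\R e\oplus H$, with $e$ of weight $0$. Define $N$ by
\[
Ne=u^d,\qquad N|_H=v\,\partial/\partial u .
\]
Assign to $e$ the limit type $(0,0)$, and to $u^{d-j}v^j$ the limit type $(-1-j,-1-j)$. This defines an admissible nilpotent orbit with split limit.

The only grading of $W$ of limit type $(0,0)$ is the one which kills $e$. By Deligne's theorem, it is $\hY(e^{iN}F)$. Hence $L(\beta)=0$, where $e^{iN}e=e+\beta$. With $w=u+iv$,
\[
\beta=i\int_0^1(u+i\tau v)^d\,d\tau
=i\int_0^1\Big(\frac{1+\tau}2\,w+\frac{1-\tau}2\,\bar w\Big)^d d\tau
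=i\sum_{j=0}^d a_j\,w^{d-j}\bar w^j,
\]
and all $a_j>0$. For $e^{iN}F$, the vector $w^{d-j}\bar w^j$ has type $(-1-j,\,-1-d+j)$. Let $c_j$ be the corresponding constant. The equation $L(\beta)=0$ reads
\[
c_ja_j=\overline{c_{d-j}}\,a_{d-j}=(1-c_j)\,a_{d-j}.
\]
So $c_j=a_{d-j}/(a_j+a_{d-j})>0$.
\end{proof}

\end{document}
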